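\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\h}{\operatorname{ht}}

\begin{document}
\title{Entropy and Diophantine Genericity on Conformal Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every ergodic $\times n$-invariant measure of positive entropy, the continued fraction of almost every point obeys the Gauss statistics. More generally, we prove pointwise equidistribution in the space of lattices for ergodic measures on conformal fractals in $\R^d$. The maps may be nonlinear, and no independence or mixing is assumed.
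\end{abstract}
\maketitle

\section{Introduction}
Suppose that a singular measure $\mu$ on $\R^d$ is produced by a dynamical system. Are its typical points approximated by rationals in the same way as Lebesgue typical points? For the middle third Cantor set, questions of this kind go back to Mahler.

Let $G=\PGL_{d+1}(\R)$, acting by projective maps on $\mathbf P^d(\R)\supset\R^d$. Let $\Gamma=\PGL_{d+1}(\Z)$, and let $m_X$ be the Haar probability measure on the space of lattices $X=\Gamma\backslash G$. We write $u(x)\in G$ for the translation by $x$, and $a_t\in G$ for the dilation $y\mapsto e^{-t}y$.

\begin{mydef}
A point $x\in\R^d$ is {\rm generic} if $\frac1T\int_0^T\delta_{\Gamma u(x)a_t}\,dt\to m_X$ as $T\to\infty$.
\end{mydef}

A generic point is neither badly approximable nor Dirichlet improvable. If $d=1$, every block of digits occurs in its continued fraction with the frequency given by the Gauss measure; see \cite{SW}. Einsiedler, Fishman and Shapira \cite{EFS} proved the following.

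\begin{thm}\label{thm:EFS}
Let $\mu$ be an ergodic $\times n$-invariant probability measure on $[0,1]$ of positive entropy. Then the continued fraction of $\mu$-almost every point contains every finite block.
\end{thm}

Shi \cite{Shi} averaged the trajectories over $\mu$ and showed that limits are multiples of $m_X$. This left open both escape of mass and pointwise convergence. Hochman and Shmerkin \cite{HS} proved that many Gauss-invariant measures are carried by normal numbers, and asked about the reverse direction. Simmons and Weiss \cite{SW} answered this for Bernoulli measures on self-similar sets. Their theorem was extended to Markov measures and to certain self-affine measures in \cite{PS,PSS}, and was made effective for self-similar measures in \cite{KL,BHZ}. These works rely on a random walk on $X$. For nonlinear fractals one knows extremality \cite{KLW,Urb}, which does not even show that badly approximable points form a null set. To our knowledge genericity has been open both for general invariant measures and for general nonlinear fractals. We treat the two cases together.

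A \emph{conformal system} is a finite family of injective $C^{1+\theta}$ maps $f_i$, $0<\theta\le1$, each defined near the closure of a bounded open convex set $O_i\subset\R^d$. Each derivative $f_i'(x)$ is an orthogonal matrix times a number in $(0,1)$. A sequence $w=(w_n)_{n\in\Z}$ is \emph{admissible} if $f_{w_{n+1}}(\overline{O_{w_{n+1}}})\subset O_{w_n}$ for all $n$. It codes the point
$$\pi(w)=\bigcap_{n\ge1}f_{w_1}\cdots f_{w_n}(O_{w_n}).$$
No separation condition is imposed. We write $\sigma$ for the shift.

\begin{mydef}
A $\sigma$-invariant probability measure $P$ on admissible sequences is {\rm non-flat} if, for almost every past $(w_n)_{n\le0}$, the conditional law of $\pi(w)$ vanishes on all $C^1$ hypersurfaces (on all points, if $d=1$).
\end{mydef}

Here is our main result.

\begin{thm}\label{thm:main}
Let $P$ be ergodic and non-flat. If $d=1$, assume that no admissible composition $f_{w_1}\cdots f_{w_n}$ agrees with an element of $\PGL_2(\Z)$ on an uncountable set. Then $\pi(w)$ is generic for $P$-almost every $w$.
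\end{thm}

Neither assumption can be dropped. A self-similar set may lie in a rational hyperplane, and finitely many branches of the Gauss map generate a set of badly approximable numbers. We obtain no rate of convergence.

The first corollary is an analogue of Host's theorem \cite{Host} for continued fractions.

\begin{cor}\label{cor:host}
Let $F$ be the map $x\mapsto\beta x \bmod 1$ for a real $\beta>1$, or a real-analytic map of $\R/\Z$ with $|F'|>1$. If $\mu$ is $F$-invariant, ergodic and of positive entropy, then $\mu$-almost every point is generic.
\end{cor}

\begin{cor}\label{cor:conf}
Consider a conformal system, which for $d=1$ satisfies the assumption of Theorem~\ref{thm:main}. Let $P$ be ergodic and $\mu=\pi_*P$. Then $\mu$-almost every point is generic in each of the following cases.
\begin{enumerate}
\item The lower local dimension of $\mu$ exceeds $d-1$ almost everywhere.
\item $P$ is a Gibbs measure for a H\"older potential on a mixing subshift of finite type, and $\pi$ maps no cylinder of this subshift into a $C^1$ hypersurface.
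\end{enumerate}
\end{cor}

\begin{cor}\label{cor:julia}
Let $J\subset\mathbb C=\R^2$ be the Julia set of a hyperbolic polynomial, and suppose that $J$ lies in no circle or line. Then almost every point of $J$ is generic with respect to any equilibrium state of a H\"older potential. This includes harmonic measure and Hausdorff measure.
\end{cor}

Our starting point is the idea of Einsiedler and Kadyrov \cite{EK}. They follow an excursion into the cusp by marking a short line or plane, which is unique by a lemma of Minkowski. The marked subspace stays short only if the point lies near a smaller affine subspace, and this costs entropy. For a general measure of dimension $s$ in the plane they conclude that mass $\frac32(s-\frac43)$ remains. For our measures an arbitrarily small cost at almost every scale is enough, and no mass escapes. The same argument shows that a trajectory cannot spend a positive proportion of its time shadowing another one ever more closely.

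The rest of the proof classifies the possible limits. It uses Ratner's shearing, Lindenstrauss' choice of good scales \cite{Lin,EL}, and the martingale form of drift due to Benoist and Quint \cite{BQ}. The resulting picture, Haar measure together with countably many finite objects, is modelled on \cite{BQ,BQ3}.

In \S\ref{sec:prelim} we state a version of Theorem~\ref{thm:main} for stationary processes. Excursions are studied in \S\ref{sec:marked} and limit measures in \S\ref{sec:mainprop}. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}, and the corollaries in \S\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}
\subsection{The space of lattices}
We use the matrices
$$u(x)=\begin{pmatrix}I&x\\0&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{-t}I&0\\0&1\end{pmatrix}.$$
The point $\Gamma g$ is the lattice spanned by the rows of $g$, scaled to covolume one. We give $X$ the metric $d_X$ induced by a left-invariant Riemannian metric on $G$. Let $U=u(\R^d)$.

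An element $v$ of the Lie algebra $\g$ is a vector field $v(y)$ on $\R^d$. We write $v=v^++v^0+v^-$ for its constant, linear and quadratic parts, and identify the Lie algebra of $U$ with $\R^d$. Then
$$\Ad(a_n)v=e^{-n}v^++v^0+e^nv^-.$$
For bounded $y$ and $n\ge0$, the element $v'=\Ad(u(y)a_n)^{-1}v$ satisfies
\begin{equation}\label{eq:shear}
v'^+=e^nv(y),\qquad |v'^0|+|v'^-|\ll|v|.
\end{equation}
The zeros of a field $v\ne0$ correspond to eigenvectors of the matrix $v$. They therefore form a finite union of proper affine subspaces.

\subsection{Stationary expansions}
\begin{mydef}\label{def:exp}
A {\rm stationary expansion} consists of the following data.
\begin{enumerate}
\item An invertible ergodic system $(B,\PP,S)$ on a standard Borel space.
\item A countably generated $\sigma$-algebra $\B_0$ such that the $\sigma$-algebras $\B_n=S^{-n}\B_0$ increase and generate.
\item A bounded $\B_1$-measurable function $c:B\to\R^d$.
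\end{enumerate}
Put $y(b)=\sum_{n\ge0}e^{-n}c(S^nb)$, and let $\omega_b$ be the conditional law of $y$ given $\B_0$. We require that almost every $\omega_b$ vanishes on all affine hyperplanes.
\end{mydef}

Set $g(b)=u(c(b))a_1$, and
$$g_n(b)=g(b)g(Sb)\cdots g(S^{n-1}b)=u(y_n(b))a_n .$$
Then $y_n$ is $\B_n$-measurable, $|y-y_n|\ll e^{-n}$, and $y(b)=g_n(b)\,y(S^nb)$.

\subsection{Adapted measures}
Define $T(b,z)=(Sb,zg(b))$ on $B\times X$. A $T$-invariant probability measure $\nu=\int\delta_b\otimes\nu_b\,d\PP(b)$ is \emph{adapted} if $b\mapsto\nu_b$ is $\B_0$-measurable. Invariance means that $\nu_{Sb}=\nu_bg(b)$.

Let $\F_0=\B_0\otimes\mathrm{Borel}(X)$ and $\F_n=T^{-n}\F_0$. These $\sigma$-algebras increase and generate. An invariant set is approximated by sets in $\F_n$ and is unchanged by $T^n$, so it lies in $\F_0$ modulo null sets. Hence the normalized restriction of an adapted measure to an invariant set is adapted.

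The measure $\PP\otimes m_X$ is adapted. It is ergodic by the Howe--Moore theorem, since $g_n(b)\to\infty$ in $G$.

\begin{thm}\label{thm:exp}
For a stationary expansion there are only countably many ergodic adapted measures $\nu^1,\nu^2,\dots$ with finitely supported fibres. Let $\Sigma^j_b$ be the support of $\nu^j_b$, and let $\Sigma_b=\bigcup_j\Sigma_b^j$. For almost every $b$ the following holds.

Let $\Phi$ be any $C^{1+\theta}$ diffeomorphism between open subsets of $\R^d$. Then for $\omega_b$-almost every $y$ in its domain, either $\Phi(y)$ is generic, or $\Phi(y)=p(y)$ for some $p\in G$ with $\Gamma p\in\Sigma_b$.
\end{thm}

\section{Marked subspaces and long excursions}\label{sec:marked}
Fix a typical $b_0$, and let $\PP_0$ be the conditional measure of $\PP$ given $\B_0$ at $b_0$. Fix $\Phi$ as in Theorem~\ref{thm:exp}. In this section ``almost surely'' means for $\PP_0$-almost every $b$ such that $y(b)$ is in the domain of $\Phi$. Implied constants may depend on $b$.

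Let $q_n\in G$ be the affine map tangent to $\Phi\circ g_n(b)$ at $0$, that is,
$$q_n(\xi)=\Phi(y_n)+e^{-n}\Phi'(y_n)\xi .$$
Put $q_n=1$ if $y_n$ is outside the domain, and put $z_n=\Gamma q_n$. Thus $z_n$ is $\B_n$-measurable. For large $n$, Taylor's formula gives
\begin{align}
q_{n+1}&=q_n\,g(S^nb)\exp O(e^{-\theta n}),\label{eq:step}\\
q_n\,u(y(S^nb))&=u(\Phi(y))\,a_n\,\Phi'(y)\exp O(e^{-\theta n}).\label{eq:true}
\end{align}

We will repeatedly use the strong law for martingale differences in the following form. If the $\xi_n$ are uniformly bounded, $\xi_n$ is $\B_{n+L}$-measurable, and $E(\xi_n|\B_n)=0$, then $\frac1N\sum_{n<N}\xi_n\to0$ almost surely.

\subsection{Short subspaces}
For a rational subspace $W$ of a lattice $z$, of dimension $1\le j\le d$, let $|W|$ be its covolume. Put
$$\h(W)=\frac{-\log|W|}{j(d+1-j)},\qquad \h(z)=\max\big(0,\max_W\h(W)\big).$$
By Mahler's criterion, $\h$ is a proper function on $X$. The following replaces the Minkowski lemma of \cite{EK}. The concave weights come from \cite{EMM}.

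\begin{lem}\label{lem:mink}
If $W\ne W'$ have the same dimension, then
$$\h(W)+\h(W')\le2\big(1-(d+1)^{-2}\big)\h(z).$$
\end{lem}
\begin{proof}
We have $|W\cap W'|\,|W+W'|\le|W|\,|W'|$, where the zero space and the whole space have covolume one. The spaces on the left have dimensions $j-i$ and $j+i$ for some $i\ge1$. With $\kappa(j)=j(d+1-j)$ we have $\kappa(j-i)+\kappa(j+i)=2\kappa(j)-2i^2$. Now take logarithms.
\end{proof}

For $\xi\in\bigwedge^j\R^{d+1}$, let $\phi_\xi(y)$ be the component of $\xi u(y)$ in $e_{d+1}\wedge\bigwedge^{j-1}\R^d$. This is an affine function of $y$, and it is not identically zero if $\xi\neq0$. With $a_L$ scaled to determinant one,
\begin{equation}\label{eq:wedge}
|\xi u(y)a_L|\ge e^{L/(d+1)}|\phi_\xi(y)|.
\end{equation}

\subsection{Marked times}
Let $\mathcal P$ consist of the maps $\phi_\xi$ with $|\xi|=1$ and the vector fields $v\in\g$ with $|v|=1$. This is a compact family of polynomial maps. The zero set of each member is contained in finitely many hyperplanes.

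\begin{lem}\label{lem:rare}
There are $\epsilon_L\to0$ with the following property. Let $L$ be large, and let $\phi_n\in\mathcal P$ be $\B_n$-measurable for each $n$. Mark the time $n$ if
$$|\phi_n(y_L(S^nb))|\le e^{-\sqrt L}.$$
Then almost surely the marked times have upper density at most $\epsilon_L$.
\end{lem}
\begin{proof}
Put $\delta_L(b)=\sup_{\phi\in\mathcal P}\omega_b\{|\phi|<2e^{-\sqrt L}\}$. Since $\mathcal P$ is compact and $\omega_b$ vanishes on hyperplanes, $\delta_L\to0$ almost everywhere. Hence $\epsilon_L=\int\delta_L\,d\PP\to0$.

The event that $n$ is marked lies in $\B_{n+L}$. As $|y-y_L|\ll e^{-L}$, its conditional probability given $\B_n$ is at most $\delta_L(S^nb)$. The claim follows from the strong law and the ergodic theorem.
\end{proof}

\subsection{The estimates}
Call a sequence $H_n\ge0$ \emph{tight} if the upper density of $\{n:H_n\ge M\}$ tends to zero as $M\to\infty$. The next lemma is deterministic.

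\begin{lem}\label{lem:exc}
Let $0<c\le C$ and $\kappa>0$. Let $H_n\ge0$ satisfy $|H_{n+1}-H_n|\le C$. Suppose that for every large $L$ there are a number $M_L$ and a set $E_L\subset\mathbb N$ such that
$$H_{n+L}\le H_n-cL\qquad\text{whenever }n\notin E_L\text{ and }M_L\le H_n\le\kappa n.$$
Suppose also that the upper density $\eta_L$ of $E_L$ tends to zero. Then either $H_n>\kappa n/4$ for all large $n$, or $(H_n)$ is tight.
\end{lem}
\begin{proof}
Assume that $H_n\le\kappa n/4$ infinitely often. We first show that $H_n<\kappa n/2$ for all large $n$.

If not, there are arbitrarily large $N'<N$ with $H_{N'}\le\kappa N'/4$ and $H_N\ge\kappa N/2$, such that $\kappa n/4<H_n<\kappa n/2$ in between. Then $N-N'\ge\kappa N/4C$. The sum of $H_{n+L}-H_n$ over $N'<n<N$ is at least $-O_L(1)$. It is also at most
$$L\big(-c(N-N'-1)+2C(\eta_L+o(1))N\big).$$
If $L$ is fixed with $2C\eta_L<c\kappa/8C$, this is a contradiction for large $N$.

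Now let $\tau$ be any limit on $[0,\infty]$ of the measures $\frac1N\sum_{n<N}\delta_{H_n}$. Take $M\ge M_L$, and put $H'_n=\max(H_n,M)$. The partial sums of $H'_{n+L}-H'_n$ are bounded below. Each term is at most $CL$, and it vanishes if $H_n<M-CL$. It is at most $-cL$ if $H_n>M+CL$, $n\notin E_L$ and $n$ is large. Therefore
$$c\,\tau(\{\infty\})\le2C\eta_L+C\,\tau([M-CL,M+CL]).$$
Letting $M\to\infty$ and then $L\to\infty$ gives $\tau(\{\infty\})=0$. As this holds for every limit $\tau$, the sequence is tight.
\end{proof}

\begin{prop}[No escape of mass]\label{prop:escape}
Almost surely $\h(z_n)$ is tight.
\end{prop}
\begin{proof}
By \eqref{eq:step} there is $C\ge1$ such that one step changes $H_n=\h(z_n)$, and every $\h(W)$, by at most $C$.

Fix $L$, and mark those subspaces $W$ of $z_n$ for which $\h(W)\ge H_n-2CL$. If $H_n\ge M_L$ with $M_L$ large, Lemma~\ref{lem:mink} shows that at most one subspace of each dimension is marked. To apply Lemma~\ref{lem:rare}, choose measurably in each dimension a subspace $W$ of $z_n$ of least covolume, and take $\phi_n=\phi_\xi$, where $\xi$ is the unit vector spanning the top exterior power of $W$. Let $E_L$ be the union of the $d$ resulting sets of marked times, together with a long initial segment of $\mathbb N$.

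Let $n\notin E_L$ and $H_n\ge M_L$. By \eqref{eq:step} and \eqref{eq:wedge}, the next $L$ steps multiply the covolume of each marked subspace by $\gg e^{L/(d+1)-\sqrt L}$. Every other subspace has height at most $H_n-CL$ at time $n+L$. So $H_{n+L}\le H_n-cL$ for some $c>0$ and all large $L$.

Apply Lemma~\ref{lem:exc} with $\kappa=8C$. The first alternative is impossible because $H_n\le H_0+Cn$.
\end{proof}

We now repeat the argument with a second trajectory in place of the cusp.

\begin{prop}[No shadowing]\label{prop:shadow}
Let $p\in G$ and $d_n=d_X(z_n,\Gamma pg_n(b))$. Almost surely, either $\Phi(y(b))\in\Gamma p\,y(b)$, or the upper density of $\{n:d_n<\eta\}$ tends to zero with $\eta$.
\end{prop}
\begin{proof}
Put $H_n=\min(\log^+(1/d_n),\theta n/2)$ and $\kappa=\theta/4$. By \eqref{eq:step}, $H_n$ has bounded increments.

When $d_n$ is small, write $z_n=\Gamma pg_n(b)\exp v_n$ with a shortest $v_n$, chosen measurably. Take $\phi_n=v_n/|v_n|$ if $v_n\ne0$, and a fixed element of $\mathcal P$ at all other times. By Proposition~\ref{prop:escape} there is a compact set $K_L$ such that the times with $z_n\notin K_L$ have upper density at most $1/L$. Let $E_L$ consist of these times, the marked times of Lemma~\ref{lem:rare}, and a long initial segment.

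Let $n\notin E_L$ and $M_L\le H_n\le\kappa n$, so that $d_n=e^{-H_n}\ge e^{-\theta n/4}$. After $L$ steps the displacement is
$$\Ad(g_L(S^nb))^{-1}v_n+O_L(e^{-\theta n}).$$
If $M_L$ is large, this is far below the injectivity radius at $z_{n+L}$. So \eqref{eq:shear} gives $d_{n+L}\gg e^{L-\sqrt L}d_n$, and hence $H_{n+L}\le H_n-L/2$. Thus Lemma~\ref{lem:exc} applies. If $H_n$ is tight we are done.

Otherwise $q_n=\gamma_npg_n(b)\exp v_n$ for all large $n$, with $\gamma_n\in\Gamma$ and $|v_n|\ll e^{-\theta n/16}$. Suppose $\gamma_{n+1}\ne\gamma_n$. Then by \eqref{eq:step} the injectivity radius at $z_{n+1}$ is $\ll e^{-\theta n/16}$. This radius changes by a bounded factor in each step, so it stays exponentially small for a time proportional to $n$. By Proposition~\ref{prop:escape} this can happen only finitely often.

So $\gamma_n$ is eventually equal to some $\gamma$. Evaluating at $0\in\R^d$ and letting $n\to\infty$ gives $\Phi(y)=\gamma p(y)$.
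\end{proof}

\section{Main Proposition and perturbations}\label{sec:mainprop}
\begin{prop}\label{prop:main}
If $\nu$ is adapted and almost every $\nu_b$ is non-atomic, then $\nu=\PP\otimes m_X$.
\end{prop}

We do not assume that $\nu$ is ergodic. This will matter in Corollary~\ref{cor:count}.

\subsection{Leafwise measures}
Let $\lambda(b,z)$ be the leafwise measure of $\nu_b$ along $U$ at $z$; see \cite[\S4]{BQ}. It is a Radon measure on $\R^d$ with $0$ in its support, defined up to a scalar. We normalize it by means of a fixed bump function. We use the following standard properties.
\begin{enumerate}
\item[(i)] $\lambda$ is $\F_0$-measurable. On a conull set, $\lambda(b,zu(r))$ is proportional to the translate of $\lambda(b,z)$ by $-r$.
\item[(ii)] $\lambda\circ T$ is proportional to the image of $\lambda$ under $r\mapsto er$. In particular $\lambda$ is $\F_{-m}$-measurable for every $m$.
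\end{enumerate}

Let $V(b,z)$ be the closed group of those $r$ for which translation by $r$ multiplies $\lambda(b,z)$ by a scalar $e^{\chi(r)}$. By (ii), $V\circ T=eV$. The distance from $0$ to the other connected components of $V$ is thus multiplied by $e$ under $T$. By Poincar\'e recurrence there are no other components, so $V$ is a linear subspace and $V\circ T=V$. Similarly the norm of $\chi$ is divided by $e$, so $\chi=0$.

It follows from \cite[\S4]{BQ} that the conditional measures of $\nu_b$ given $V$ are $u(V)$-invariant.

\subsection{Perturbations of the past}
Write $T^{-m}(b,z)=(S^{-m}b,z_{-m})$. Since $\nu$ is adapted and invariant, the conditional measure of $\nu$ given $\F_{-m}$ at $(b,z)$ is the law of
\begin{equation}\label{eq:resample}
\big(b',\,z_{-m}\,g_m(S^{-m}b')\big).
\end{equation}
Here $b'$ is distributed according to the conditional measure of $\PP$ given $\B_{-m}$ at $b$. The law of $b'$ does not depend on $z$. By (ii), $\lambda$ takes the value $\lambda(b,z)$ at almost every point \eqref{eq:resample}.

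\begin{lem}\label{lem:drift}
Under the assumptions of Proposition~\ref{prop:main}, $V\ne0$ almost everywhere.
\end{lem}
\begin{proof}
Otherwise we restrict $\nu$ to the invariant set $\{V=0\}$, keeping the same function $\lambda$. So assume $V=0$ almost everywhere.

\emph{Good points.} Fix a Polish topology on $B$ and a small $\epsilon>0$. Choose a compact set $K$ with $\nu(K)>1-\epsilon$ on which $\lambda$ is continuous, (i) holds, and $V=0$. Choose $\eta>0$ such that the set
$$B_1=\big\{b:\ \omega_b\{y:|v(y)|\le2\eta\}\le\tfrac1{10}\text{ for all }v\in\g,\ |v|=1\big\}$$
has measure greater than $1-\epsilon$. Let $K_1$ be the set of points in $K\cap(B_1\times X)$ at which
$$\sup_m\nu(K^c\,|\,\F_{-m})\le\tfrac1{10}$$
and the statements made about \eqref{eq:resample} hold for all $m$. By Doob's inequality, $\nu(K_1)>1-12\epsilon$.

Let $K_2$ be the set of points whose backward orbit, for every $N\geq1$, is outside $K_1$ at no more than $N/100$ of the first $N$ times. By the maximal ergodic theorem, $\nu(K_2)>0$ if $\epsilon$ is small.

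\emph{Nearby pairs.} The measure $\int\delta_b\otimes\nu_b\otimes\nu_b\,d\PP$ is invariant under the diagonal skew product. This map multiplies the function $\inf\{|r|:z'=zu(r)\}$ by $e$. By recurrence the function is almost everywhere $0$ or $\infty$. It is not $0$, because $\nu_b$ has no atoms.

Hence there are points $(b,z)$ and $(b,z\exp v)$ in $K_2$ with $v$ arbitrarily small and $(v^0,v^-)\ne0$. We take a sequence of such pairs with $v\to0$.

\emph{Choice of scales.} At time $-n$ the displacement of the pair is $v_n=\Ad(g_n(S^{-n}b))v$, and
$$|v_n|\asymp\max(e^{-n}|v^+|,|v^0|,e^n|v^-|).$$
Let $N$ be the real number with $\max(e^N|v^0|,e^{2N}|v^-|)=1$. Then $N\to\infty$ as $v\to0$. For integers $n\in[N,3N/2]$ put
$$k(n)=\big\lfloor\log\max(e^n|v^0|,e^{2n}|v^-|)\big\rfloor .$$
Before rounding, this function vanishes at $N$ and has slopes $1$ or $2$. So $k(n)$ is injective and takes values in $[0,N]$. With $k=k(n)$ and $m=n-k$ we have
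\begin{equation}\label{eq:scales}
m\ge N/2,\qquad e^m|v_n|\asymp1,\qquad|v_k|\ll\max(|v|,e^{-N}).
\end{equation}
There are at least $N/2-1$ values of $n$. By the definition of $K_2$ we can choose one such that $S^{-n}b\in B_1$ and both points of the pair lie in $K_1$ at time $-k$.

\emph{Drift.} Apply \eqref{eq:resample} to the two points at time $-k$, with this $m$ and the same $b'$. We obtain points $(b',\zeta)$ and $(b',\zeta\exp v')$, where
$$v'=\Ad(u(y')a_m)^{-1}v_n,\qquad y'=y_m(S^{-m}b').$$
The point $y'$ is within $O(e^{-m})$ of a random point with law $\omega_{S^{-n}b}$. So with probability at least $7/10$ both new points lie in $K$ and $|v_n(y')|\ge\eta|v_n|$. We choose such a $b'$, for which also $\lambda$ has the same values at the new points as at the two old ones.

By \eqref{eq:shear} and \eqref{eq:scales}, we have $\eta\ll|v'^+|\ll1$, while $v'^0$ and $v'^-$ tend to zero. The two old points lie in $K$, and their distance tends to zero by \eqref{eq:scales}. So their values of $\lambda$ approach each other.

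Passing to a limit, we find points $(b'',\zeta'')$ and $(b'',\zeta''u(r))$ in $K$ with $r\ne0$ and equal values of $\lambda$. By (i), $r\in V(b'',\zeta'')$. This is a contradiction.
\end{proof}

\subsection{Proof of the Main Proposition}
Let $z=\Gamma h$. Let $\mathfrak h$ be the smallest rational subspace of $\g$ containing $\Ad(h)V(b,z)$, and let $\xi_{\mathfrak h}$ be a primitive integral vector in its top exterior power. The vector
$$\xi(b,z)=\pm\Ad(h)^{-1}\xi_{\mathfrak h}$$
is well defined up to sign and is $\F_0$-measurable. It satisfies $\xi\circ T=\pm\Ad(g(b))^{-1}\xi$.

We have $g(b)u(y(Sb))=u(y(b))a_1$. Hence $\tilde\xi=\Ad(u(y(b)))^{-1}\xi$ satisfies $\tilde\xi\circ T=\pm\Ad(a_1)^{-1}\tilde\xi$. By recurrence its components of non-zero weight vanish. In other words, $\xi$ is annihilated by the dilation field centred at $y(b)$.

For a fixed $\xi$, the set of centres with this property is an affine subspace of $\R^d$. The conditional law of $y$ given $\F_0$ is $\omega_b$, so this subspace is all of $\R^d$. Thus $\xi$ is fixed by $U$ and by all $a_t$. In a non-trivial irreducible representation of $\g$, the $U$-fixed vectors have non-zero weight for $a_t$. Therefore $\g$ annihilates $\xi$, and $\mathfrak h$ is an ideal. By Lemma~\ref{lem:drift}, $\mathfrak h=\g$ almost everywhere.

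Finally, $\nu_b$ is an average of $u(V)$-invariant ergodic measures. By Ratner's theorem \cite{Rat}, each of them is the homogeneous measure on a closed orbit $\Gamma Hh$, where $H$ is connected and contains $hu(V)h^{-1}$. The Lie algebra of $H$ is rational \cite[\S3]{Shah}. It contains $\mathfrak h$ at every point of the orbit. So for almost every component it equals $\g$, and $\nu_b=m_X$.\qed

\begin{cor}\label{cor:count}
There are only countably many ergodic adapted measures $\nu^j$ with finitely supported fibres. Every adapted measure is a convex combination of these and $\PP\otimes m_X$.
\end{cor}
\begin{proof}
Let $\nu$ be adapted. The function $\nu_b(\{z\})$ is $T$-invariant. On its zero set, $\nu$ is a multiple of $\PP\otimes m_X$ by Proposition~\ref{prop:main}. On the set where it is at least $1/k$, the fibres have at most $k$ points, and every invariant subset of positive measure has measure at least $1/k$. So this set splits into finitely many ergodic adapted pieces. Thus the ergodic decomposition of every adapted measure is purely atomic.

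The ergodic adapted measures form a Borel subset of a standard Borel space. If this set were uncountable, it would carry a non-atomic probability measure. The barycentre would be an adapted measure with non-atomic ergodic decomposition, which is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:exp}]
The first statement is Corollary~\ref{cor:count}.

Choose a countable algebra $\mathcal A$, over $\mathbb Q$, of bounded Borel functions on $B$. We require that it separates points and is stable under $S^{\pm1}$ and $E(\cdot|\B_0)$. We also require that it contains the constants, the coordinates of $c$, and the functions $b\mapsto\nu_b^j(\varphi)$ for all $j$ and all $\varphi$ in a countable dense subset of $C_c(X)$.

Replace $B$ by the spectrum of the uniform closure of $\mathcal A$. Then $B$ is a compact metric space, and $S$, $c$, $y$ and $b\mapsto\nu_b^j$ are continuous. Almost every orbit of $S$ equidistributes with respect to $\PP$.

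We return to the setting of \S\ref{sec:marked}. Assume that $\Phi(y(b))\ne p(y(b))$ for all $p$ with $\Gamma p\in\Sigma_{b_0}$. Let $\nu$ be a limit of the measures
$$\frac1N\sum_{n<N}\delta_{(S^nb,z_n)}.$$
By Proposition~\ref{prop:escape}, $\nu$ is a probability measure. It projects to $\PP$, and it is $T$-invariant by \eqref{eq:step}.

Next we check that $\nu$ is adapted. Let $\psi\in\mathcal A$, and let $\varphi$ be in our dense set. If $\psi$ is $\B_L$-measurable, the strong law gives almost surely
$$\frac1N\sum_{n<N}\big(\psi-E(\psi|\B_0)\big)(S^nb)\,\varphi(z_n)\to0 .$$
A general $\psi\in\mathcal A$ is the $L^1$ limit of the functions $E(\psi|\B_L)\in\mathcal A$. So the same holds for it, by equidistribution in $B$. Thus $\nu(\psi\otimes\varphi)=\nu(E(\psi|\B_0)\otimes\varphi)$, which says that $\nu$ is adapted.

Suppose that $\nu\ge\alpha\nu^j$ for some $j$ and $\alpha>0$. For every $\eta>0$, the set of $(b',z)$ such that $\nu^j_{b'}$ charges the open $\eta$-ball at $z$ is open, and its $\nu$-measure is at least $\alpha$. Moreover $\Sigma^j_{S^nb}=\Sigma^j_{b_0}g_n(b)$, and $\Sigma_{b_0}^j$ is finite. So the second alternative of Proposition~\ref{prop:shadow} fails for some $\Gamma p\in\Sigma^j_{b_0}$. The first alternative is excluded by our assumption. As $\Sigma_{b_0}$ is countable, this situation has probability zero.

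By Corollary~\ref{cor:count}, every limit $\nu$ equals $\PP\otimes m_X$. Hence $z_nu(y(S^nb))$ equidistributes in $X$. By \eqref{eq:true}, so does $\Gamma u(\Phi(y))a_n$. Averaging over $a_s$ with $0\le s\le1$ shows that $\Phi(y)$ is generic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Linearization.} We use the standard limit geometry of a conformal system; compare \cite{BF}. Fix points $o_i\in O_i$, and let $\rho<1$ bound all the norms $|f_i'|$. For an admissible $w$ put $o=o_{w_0}$ and
$$F_n=f_{w_{-n}}\cdots f_{w_0},\qquad h_{w,n}=F_n'(o)^{-1}\big(F_n-F_n(o)\big).$$
Conjugation by a conformal matrix preserves norms. So the chain rule gives
$$h_{w,n+1}'(x)=\big(I+O(\rho^{\theta n})\big)h'_{w,n}(x).$$
The same computation, with two points $x,x'$, bounds the H\"older norm of $h_{w,n}'$ uniformly. Hence $h_{w,n}$ converges to a conformal $C^{1+\theta}$ local diffeomorphism $h_w$ on $O_{w_0}$. It depends only on the past of $w$, and $|h_w'|\asymp1$. From the definition,
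\begin{equation}\label{eq:lin}
h_w\circ f_{w_1}=\hat g(w)\circ h_{\sigma w},
\end{equation}
where $\hat g(w)$ is the similarity tangent to $h_w\circ f_{w_1}$ at $o_{w_1}$. It depends only on $(w_n)_{n\le1}$.

After grouping the letters into long blocks, we may assume that the linear part of $\hat g(w)$ is $e^{-\tau(w)}k(w)$, with $1\le\tau\ll1$ and $k(w)\in O(d)$. The grouping may destroy ergodicity, which we restore below.

\emph{Suspension.} Let $B$ be the set of $b=(w,s,k)$ with $0\le s<\tau(w)$ and $k\in O(d)$. Let $\PP$ be proportional to $dP\,ds\,dk$. Let $S$ be the time-one map of the flow in $s$, with the identification
$$(w,\tau(w),k)\sim(\sigma w,0,k\,k(w)).$$
Let $\B_0$ be generated by $s$, $k$ and $(w_n)_{n\le1}$. Then the $\B_n$ increase and generate.

Write $R_b=e^sk$. Put $g(b)=R_b\,\hat g(w)R_{Sb}^{-1}$ if $Sb$ lies over $\sigma w$, and $g(b)=R_bR_{Sb}^{-1}$ otherwise. In both cases $g(b)=u(c(b))a_1$, where $c$ is bounded and $\B_1$-measurable. The bounded function $b\mapsto R_bh_w(\pi(w))$ satisfies the equation $y(b)=g(b)y(Sb)$, by \eqref{eq:lin}. Therefore
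$$y(b)=R_b\,h_w(\pi(w)).$$

The conditional law of $\pi(w)$ given $\B_0$ is absolutely continuous with respect to its law given $(w_n)_{n\le0}$. Since $P$ is non-flat, $\omega_b$ vanishes on hyperplanes. As in \S\ref{sec:prelim}, the $S$-invariant sets lie in $\B_0$ modulo null sets. So passing to an ergodic component does not change the measures $\omega_b$. Almost every component is thus a stationary expansion, and we work with one of them.

\emph{The exceptional points.} Apply Theorem~\ref{thm:exp} to countably many local inverses $\Phi$ of $R_bh_w$. Suppose that $\pi(w)$ fails to be generic with positive probability. Then for some $j$ the set
$$E=\{(b,\Gamma p):\pi(w)\in\Gamma p\,y(b)\}$$
has positive $\nu^j$-measure.

The orbit $\Gamma p\,y(b)\subset\mathbf P^d(\R)$ is unchanged when $T$ is applied to $(b,\Gamma p)$. By Poincar\'e recurrence to $E$, with positive probability $\pi(w)\in\Gamma\pi(\sigma^nw)$ for some $n\ge1$. Hence some admissible composition $f=f_{w_1}\cdots f_{w_n}$ agrees with some $\gamma\in\Gamma$ on a set of positive $\pi_*P$-measure. Note that $\pi_*P$ vanishes on $C^1$ hypersurfaces, because $P$ is non-flat.

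If $d=1$, this set is uncountable, contrary to our assumption. If $d\ge2$, the conformal map $f$ is real-analytic. A proper analytic subset lies in countably many $C^1$ hypersurfaces, so $f=\gamma$ on $O_{w_n}$. A conformal projective map preserves the angles of triangles, so it is a similarity. But an affine element of $\Gamma$ preserves volume, whereas $f$ contracts. This contradiction completes the proof.
\end{proof}

\section{Non-flat measures}\label{sec:cor}
Let $P$ be ergodic, and write $P^-$ for the conditional law of the future given $(w_n)_{n\le0}$. The ergodic theorem and the Shannon--McMillan--Breiman theorem give, almost everywhere,
\begin{equation}\label{eq:smb}
\lim_{n}-\tfrac1n\log P^-[w_1\dots w_n]=\lim_n-\tfrac1n\log P[w_1\dots w_n]=h_P(\sigma).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:host}]
Use the maps $f_i(x)=\tilde F^{-1}(x+i)$ on a long interval, where $\tilde F(x)=\beta x$ or $\tilde F$ is a lift of $F$ to $\R$. The itineraries carry $\mu$ to an ergodic measure $P$ of positive entropy, and $\pi$ is injective on a conull set. By \eqref{eq:smb}, $P^-$ has no atoms. So $P$ is non-flat.

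A composition of the $f_i$ is an analytic contraction of $\R$. If it agreed with $\gamma\in\PGL_2(\Z)$ on an uncountable set, it would equal $\gamma$. Then $\gamma$ would have no pole, and so would have slope $\pm1$. This is impossible, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conf}]
In each case we show that $P$ is non-flat.

(1) Up to a null set, $\mu$ is carried by countably many sets $A$ on which $\mu(B(x,r))\ll r^s$ for some $s>d-1$. Fix one of them, a typical past, and $\epsilon>0$. By \eqref{eq:smb}, $P^-$ is carried by countably many sets $E$ on which $P^-[w_1\dots w_n]\ll e^{\epsilon n}P[w_1\dots w_n]$.

Cylinders of length $C\log(1/r)$ have images of diameter less than $r$. So for $x\in A$,
$$P^-\big(E\cap\pi^{-1}B(x,r)\big)\ll r^{-C\epsilon}\mu(B(x,2r))\ll r^{s-C\epsilon}.$$
For small $\epsilon$ the exponent exceeds $d-1$. Hence $\pi_*P^-$ vanishes on hypersurfaces.

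(2) The construction of $B$, $y$ and $\omega_b$ in \S\ref{sec:proof} does not use non-flatness. Put
$$\Delta(b)=\inf_H\int\operatorname{dist}(y,H)\,d\omega_b(y),$$
where $H$ ranges over affine hyperplanes. Suppose that $\omega_b$ charges a $C^1$ hypersurface $Z$, and condition on $\B_0$. On the event $y\in Z$, the conditional probability of this event given $\B_n$ tends to one. Also, in any bounded region, $g_n(b)^{-1}Z$ is within $o(1)$ of a hyperplane. So $\Delta(S^nb)\to0$ on this event.

If $P$ fails to be non-flat, it follows by recurrence that $\Delta=0$ on a set of positive measure. For such $b$ the measure $\omega_b$ is carried by a hyperplane. So the conditional law of $\pi(w)$ given $\B_0$ is carried by a relatively closed $C^1$ hypersurface. By the Gibbs property, the support of this law is the image of a cylinder. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:julia}]
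Take a fine Markov partition of $J$ and a small disc around each of its elements. The inverse branches of a high iterate of the polynomial on these discs form a conformal system. Equilibrium states correspond to Gibbs measures, and the image of each cylinder contains a relatively open subset of $J$. By \cite{ES}, if such a subset lies in a smooth curve, then $J$ lies in a circle or a line. So Corollary~\ref{cor:conf}(2) applies.

Harmonic measure is the measure of maximal entropy, and Hausdorff measure on $J$ is equivalent to an equilibrium state.
\end{proof}

\end{document}
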